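\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\s}{\mathfrak s}
\newcommand{\LM}{\mathrm{LM}}
\newcommand{\LMbar}{\overline{\mathrm{LM}}}
\newcommand{\BF}{\mathrm{BF}}
\newcommand{\FBF}{\mathrm{FBF}}
\newcommand{\SWF}{\mathrm{SWF}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Pin}{\mathrm{Pin}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}

\title{Diffeomorphisms of the 4-sphere, mirror images and Brieskorn spheres}
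\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We embed the Brieskorn sphere $\Sigma(2,3,13)$ in the standard $4$--sphere in such a way that the Dehn twist along it is not smoothly isotopic to the identity, and such that the mirror image of the twist is isotopic neither to the twist nor to its inverse. It follows that the smooth mapping class group of $S^4$ surjects onto $\Z/2\oplus\Z/2$, even after dividing by Gay's twin twists. Once orientation reversing diffeomorphisms are included, the group is nonabelian. The twist is detected by the families Bauer--Furuta invariant for one orientation of $S^4$ and not for the other.
\end{abstract}

\maketitle

\section{Introduction}

Write $\Diff(S^4)$ for the group of diffeomorphisms of the $4$--sphere and $\Diff^+(S^4)$ for the subgroup preserving orientation. Gay~\cite{Gay} proposed to study the abelian group $\pi_0(\Diff^+(S^4))$ by looking for generators that resemble Dehn twists on surfaces. He found such generators, namely twists along certain Montesinos twins, for a natural subgroup $\mathcal M_0$. Gay and Hartman~\cite{GayHartman} showed that $\mathcal M_0$ is the subgroup generated by twists along all twins with an unknotted component, and that it has order at most two. Gabai, Gay and Hartman~\cite{GGH} have announced that it is nontrivial.

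Recently Kang, Park and Taniguchi~\cite{KPT} proved that $\pi_0(\Diff^+(S^4))\neq 0$. They use the homomorphism
\[ \LM_X:\pi_0(\Diff^+(X))\to\Z/2 \]
which the $\Pin(2)$--equivariant families Bauer--Furuta invariant of Lin and Mukherjee~\cite{LinMukherjee} provides for every oriented homology $4$--sphere $X$. They show that $\LM=\LM_{S^4}$ vanishes on $\mathcal M_0$, and that it is nonzero on the deck involution of the double cover branched along a Cappell--Shaneson knot.

In this paper we show that there is a second, independent homomorphism to $\Z/2$, and that Dehn twists realize all values of the pair. Fix a reflection $r$ of $S^4$, call $\overline f=r\circ f\circ r$ the \emph{mirror image} of $f$, and set
\[ \LMbar(f)=\LM(\overline f)=\LM_{-S^4}(f). \]
All manifolds, embeddings and isotopies are smooth unless we say otherwise, and homology has integer coefficients. Throughout,
\[ Y=\Sigma(2,3,13)=\{x^2+y^3+z^{13}=0\}\cap S^5 \]
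is oriented as the link of a singularity, and $\rho_\theta(x,y,z)=(e^{39i\theta}x,e^{26i\theta}y,e^{6i\theta}z)$ is its circle action.

\begin{definition}
Suppose that $Y$ is embedded in a $4$--manifold, with tubular neighborhood $[0,1]\times Y$. Choose a smooth function $\theta:[0,1]\to[0,2\pi]$ which is $0$ near $0$ and $2\pi$ near $1$. The \emph{Dehn twist along $Y$} is the diffeomorphism $\tau$ given by $(t,p)\mapsto(t,\rho_{\theta(t)}(p))$ on this neighborhood and by the identity elsewhere.
\end{definition}

Our main result is:

\begin{theorem}\label{T:Main}
There is an embedding of $\Sigma(2,3,13)$ in the standard $S^4$ whose Dehn twist $\tau$ satisfies
\[ \LM(\tau)=1\qquad\text{and}\qquad\LMbar(\tau)=0. \]
Consequently
\[ (\LM,\LMbar):\pi_0(\Diff^+(S^4))/\mathcal M_0\longrightarrow\Z/2\oplus\Z/2 \]
is surjective, and it sends the Dehn twists $\tau$ and $\overline\tau$ to a basis.
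\end{theorem}

In every dimension $n\neq4$, the mirror image of an orientation preserving diffeomorphism of $S^n$ is isotopic to its inverse. For $n\leq3$ there is only one isotopy class. For $n\geq5$, Cerf's theorem~\cite{Cerf} identifies $\pi_0(\Diff^+(S^n))$ with the group of homotopy $(n+1)$--spheres, in which reversing orientation is inversion. Dimension four is the one exception.

\begin{corollary}\label{C:Group}
The mirror image $\overline\tau$ is isotopic to neither $\tau$ nor $\tau^{-1}$. The full mapping class group $\pi_0(\Diff(S^4))$ surjects onto the dihedral group of order eight, and so is nonabelian. The orientation reversing diffeomorphism $r\circ\tau$ is not isotopic to any involution.
\end{corollary}

This asymmetry is also what is needed in order to descend to the nonorientable quotient of $S^4$.

\begin{corollary}\label{C:RP4}
There is a diffeomorphism of $\RP^4$ which is topologically but not smoothly isotopic to the identity. The space of positive scalar curvature metrics on $\RP^4$ is disconnected, and the space of such metrics on $S^4$ has at least four components.
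\end{corollary}

That the last of these spaces is disconnected was proved in~\cite{KPT}.

Theorem~\ref{T:Main} rests on the observation that the invariant of a Dehn twist along $Y$ depends on only one of the two sides of $Y$, and that the orientation decides which one. In Section~\ref{S:Balls} we construct two homology balls $C_0$ and $C_1$, each with oriented boundary $Y$. We then prove the following two statements about them.

\begin{theorem}\label{T:Standard}
The closed manifold $C_1\cup_Y-C_0$ is diffeomorphic to $S^4$.
\end{theorem}

\begin{theorem}\label{T:OneSide}
Let $C$ and $C'$ be homology balls with $\partial C=Y$ and $\partial C'=-Y$, and let $\tau$ be the Dehn twist along $Y$ in $C\cup_Y C'$.
\begin{enumerate}
\item The value $\ell(C)=\LM_{C\cup C'}(\tau)\in\Z/2$ does not depend on $C'$.
\item We have $\ell(C_0)\neq\ell(C_1)$.
\end{enumerate}
\end{theorem}

Dehn twists along Brieskorn spheres were first shown to be exotic by Konno, Mallick and Taniguchi~\cite{KMT}, whose examples include the boundary twist of a contractible manifold bounded by $Y$. See also \cite{KLMM,KPTDehn,KMPW}. Those results do not detect a twist in $S^4$. From that circle of work we take the idea of comparing a filling of $Y$ with one over which the circle action extends.

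Two further ideas are borrowed. Capping off the twice punctured disk of a twist knot with vanishing cycles is the double node technique of Fintushel and Stern~\cite{FSDoubleNode}. Our variant lets the disk wind around the circle factor, so that the two vanishing cycles of a cusp suffice. That knot surgery on twist knots can be carried out by a torus twist on the product of a figure-eight knot exterior with an interval was discovered by Gompf~\cite{Gompf}, and the same product appears in Section~\ref{S:Standard}.

We do not compute $\pi_0(\Diff^+(S^4))$. Since our invariants take values in $\Z/2$, they also cannot settle the first of the following questions.

\begin{question}
Is $\tau^2$ isotopic to the identity? Is $\pi_0(\Diff^+(S^4))$ finite?
\end{question}

\begin{question}
Is the kernel of $(\LM,\LMbar)$ on $\pi_0(\Diff^+(S^4))$ equal to $\mathcal M_0$?
\end{question}

A positive answer to the second question would show that the group is generated by three Dehn twists: $\tau$, $\overline\tau$ and one twin twist.

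After the construction in Section~\ref{S:Balls}, we prove Theorem~\ref{T:Standard} in Section~\ref{S:Standard}. The two parts of Theorem~\ref{T:OneSide} occupy Sections~\ref{S:OneSide} and~\ref{S:TwoSides}. The last section deduces Theorem~\ref{T:Main} and its corollaries.

\section{From twist knots to homology balls}\label{S:Balls}

We will obtain $C_0$ by removing a disk from a neighborhood of a cusp fiber, and $C_1$ by removing a disk from the same neighborhood after a knot surgery.

Let $L_1\cup L_2\subset S^3$ be the Hopf link, spanned by round disks $\Delta_1$ and $\Delta_2$ which meet in one clasp. Identify its exterior with $T^2\times I$ so that $T^2\times\{0\}=\partial\nu(L_1)$ and so that $\Delta_i$ meets the exterior in an annulus $a_i\times I$. Here $a_1$ and $a_2$ are simple closed curves in $T^2$ crossing at a single point $x_0$. Note that $a_1\times\{1\}$ is a meridian of $L_2$ and $a_2\times\{0\}$ is a meridian of $L_1$.

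Choose a small open disk $B\subset T^2$ away from $a_1\cup a_2$, and put $T=T^2\setminus B$. Join $L_1$ to $L_2$ by a band which runs through $B\times I$ with vertical core. The two disks and the band form an immersed disk $\Delta$ with one clasp, whose boundary is a twist knot. Choose the number of half twists in the band so that this knot is trivial, and call it $K_0$.

Let $u\subset T\times\{1/2\}$ be an interior curve which is parallel to $\partial T\times\{1/2\}$ and disjoint from $\Delta$. It is an unknot encircling the band. Surgery on $u$ with coefficient $+1$ returns $S^3$ and puts a full twist in the band, turning $K_0$ into a knot $K_1$. The oriented resolution of a crossing in the band is the Hopf link, so the skein relation gives the Alexander polynomial
\begin{equation}\label{E:Alexander}
\Delta_{K_1}(t)=1\pm(t-2+t^{-1}).
\end{equation}
For $n=0,1$, let $E_n$ be the exterior of $K_n$. Then $E_1$ is obtained from $E_0$ by surgery on $u$. Since $u$ has linking number zero with $K_0$, the identification $\partial E_1=\partial E_0$ preserves meridians and longitudes.

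Let $s$ be an arc running across the band. The exterior of $L_1\cup L_2\cup\text{band}$ is $T\times I$, and this is also the exterior of the graph $K_0\cup s$. Therefore
\begin{equation}\label{E:Exterior}
E_0=(T\times I)\cup(D^2\times s),
\end{equation}
where the second piece is a $2$--handle with cocore $s$. The part of $\Delta$ lying in $E_0$ is an immersed pair of pants
\[ \Pi=(a_1\times I)\cup(a_2\times I)\cup(\delta\times s), \]
where $\delta$ is a diameter of $D^2$. Its only self-intersection is the arc $\{x_0\}\times I$. Because $\Pi$ misses $u$, it lies in $E_1$ as well.

We now lift $\Pi$ to an embedded surface in $S^1\times E_n$, where $S^1=\R/\Z$. Choose a degree one map $\phi:a_2\to S^1$ with $\phi(x_0)\neq0$ which vanishes near the arc along which the strip $\delta\times s$ is attached to $a_2\times\{1\}$. Extend $\phi$ to the abstract surface $\Pi$ by making it independent of the $I$ coordinate on $a_2\times I$, and zero on the other two pieces. The two sheets along $\{x_0\}\times I$ receive different values, so the graph of $\phi$ is a properly embedded pair of pants
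\[ P\subset S^1\times E_n. \]
Put $Q=S^1\times T$, let $\gamma_1=\{0\}\times a_1\subset Q$, and let $\gamma_2\subset Q$ be the graph of $\phi$ over $a_2$. These curves are disjoint, and
\[ P\cap(Q\times I)=(\gamma_1\cup\gamma_2)\times I. \]

The $3$--torus $\partial(S^1\times E_n)$ is fibered over a circle by the tori $F=S^1\times\text{(meridian)}$. Two boundary components of $P$ are $\gamma_1\times\{1\}$ and $\gamma_2\times\{0\}$. They lie in different fibers, and their classes form a basis of $H_1(F)$ because $\phi$ has degree one on $a_2$. The third boundary component $\lambda$ lies over a parallel of $K_n$, so it is a section of this fibration.

\begin{definition}
Let $N_n$ be obtained from $S^1\times E_n$ by attaching $2$--handles $h_1$ and $h_2$ along $\gamma_1\times\{1\}$ and $\gamma_2\times\{0\}$, each with framing $-1$ relative to the fiber containing it. Let $D\subset N_n$ be the union of $P$ with the cores of $h_1$ and $h_2$. This is a properly embedded disk with boundary $\lambda$, and we define
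\[ C_n=N_n\setminus\nu(D). \]
\end{definition}

The pairs $(N_0,D)$ and $(N_1,D)$ differ only inside $S^1\times\nu(u)$, which is disjoint from $D$. In particular $\partial C_0=\partial C_1$, and we always use this identification.

\begin{lemma}\label{L:Boundary}
Each $C_n$ is a homology ball with oriented boundary $\Sigma(2,3,13)$.
\end{lemma}

\begin{proof}
The manifold $N_n$ has the homology of $S^2$, with generator $[F]$. It is obtained from $C_n$ by attaching a $2$--handle with cocore $D$, and $D$ meets $F$ algebraically once. So $C_n$ is a homology ball.

To identify the boundary we may take $n=0$. Then $S^1\times E_0=F\times D^2$, and $N_0$ is a genus one Lefschetz fibration over the disk with two vanishing cycles that meet once. This is the cusp neighborhood. It is the $4$--ball with a $0$--framed $2$--handle attached along the right-handed trefoil, and the cocore of that handle is a section $D_*=\{\mathrm{pt}\}\times D^2$; see \cite[Chapter~8]{GS}.

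The boundary $\partial N_0$ is a torus bundle whose monodromy $A$ has $\det(A-\id)=1$. Isotopy classes of sections correspond to elements of $\operatorname{coker}(A-\id)=0$. Hence $\lambda$ is isotopic through sections to $\partial D_*$, which is a meridian of the trefoil.

It remains to find the framing that $D$ induces on $\lambda$. Let $\xi$ be the vector field along the $S^1$ factor of $S^1\times E_0$. On the boundary it is tangent to the fibers $F$. The bundle $\partial N_0$ is obtained from this $3$--torus by regluing along two fibers by Dehn twists about $\gamma_1$ and $\gamma_2$. Since $\xi$ is transverse to $\gamma_i$, that curve has rotation number zero with respect to $\xi$, and the Dehn twist preserves $\xi$ up to a homotopy supported near $\gamma_i$. So $\xi$ extends from the complement of the attaching regions to a nowhere zero field on $\partial N_0$ tangent to the fibers. This field frames every section, compatibly with isotopies through sections. On $\partial D_*$ it gives the framing that extends over $D_*$, which is the $0$--framing of the meridian.

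The field $\xi$ is nowhere tangent to the graph $P$, and it induces the fiber framing on the two attaching circles. So if a further $2$--handle is attached along $\lambda$ with framing $m$ relative to $\xi$, then $D$ closes up to a sphere of self-intersection $m-1-1$. The framing that extends over $D$ is therefore $m=2$.

Thus $\partial C_0$ is surgery on the $0$--framed right-handed trefoil together with a $2$--framed meridian. By a slam dunk this is $-1/2$ surgery on the right-handed trefoil, which is $\Sigma(2,3,13)$.
\end{proof}

\begin{lemma}\label{L:K3}
There is a compact $4$--manifold $W$ with $\partial W=-Y$, $b_1(W)=0$ and $b^+(W)=3$, and a spin$^c$ structure $\s$ on $W$, such that
\[ \SW(C_0\cup W,\s)=0\qquad\text{and}\qquad\SW(C_1\cup W,\s)=\pm1. \]
Here $\s$ is extended over $C_n$ in the only possible way.
\end{lemma}

\begin{proof}
Embed $N_0$ as a neighborhood of a cusp fiber in an elliptic K3 surface, and let $W$ be the complement of the interior of $C_0$. Then $C_1\cup W$ is obtained from K3 by replacing $F\times D^2=S^1\times E_0$ with $S^1\times E_1$, matching longitudes. This is knot surgery with the knot $K_1$. By Fintushel and Stern~\cite{FSKnots}, its Seiberg--Witten invariant in the spin$^c$ structure with $c_1$ dual to $2j[F]$ is, up to sign, the coefficient of $t^j$ in $\Delta_{K_1}(t)$. For K3 itself the invariant vanishes unless $c_1=0$. A parallel copy of $F$ lies in $W$, so we may take $c_1(\s)$ dual to $2[F]$ and apply~\eqref{E:Alexander}.
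\end{proof}

\section{Fitting the two balls together}\label{S:Standard}

To prove Theorem~\ref{T:Standard} we cut $C_0$ along the decomposition~\eqref{E:Exterior}.

\begin{lemma}\label{L:Product}
Let $J$ be the exterior of the figure-eight knot. The manifold $C_0$ is obtained from $M=J\times I$ by attaching one $2$--handle. In this description the torus $S^1\times u$ is an interior parallel copy of $\partial J\times\{1/2\}$, and $u$ corresponds to the longitude.
\end{lemma}

\begin{proof}
Let $M$ be the part of $C_0$ that lies in $(Q\times I)\cup h_1\cup h_2$. It is the complement there of two disks, each the union of $\gamma_i\times I$ with the core of $h_i$.

In general, suppose that a $2$--handle is attached to $Q\times I$ along $\gamma\times\{1\}$. The union of $\gamma\times I$ with the core is the cocore of the same handle viewed upside down. Removing its neighborhood therefore leaves the product of $I$ with the result of surgery on $\gamma\subset Q$. All of this happens inside $\nu(\gamma)\times I$, so we can apply it to $\gamma_1$ and, with $I$ reversed, to $\gamma_2$.

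Hence $M=J\times I$, where $J$ is obtained by surgery on $\gamma_1\cup\gamma_2\subset Q$. The handles $h_1$ and $h_2$ were attached to opposite ends of $Q\times I$, whose boundary orientations are opposite. So, relative to the framing $\xi$, one of the two surgery coefficients is $+1$ and the other is $-1$.

Since $T$ retracts to $a_1\cup a_2$, there is a map $\psi:T\to S^1$ which is zero on $a_1$ and equal to $\phi-\phi(x_0)$ on $a_2$. The diffeomorphism $(t,x)\mapsto(t-\psi(x),x)$ of $Q$ preserves $\xi$ and the isotopy class of $\partial T$ in $\partial Q$. It carries $\gamma_1$ and $\gamma_2$ to $\{0\}\times a_1$ and $\{\phi(x_0)\}\times a_2$. For a curve in $\{t\}\times T$, the framing $\xi$ agrees with the surface framing. Thus $J$ is the mapping torus of a Dehn twist about $a_1$ composed with a Dehn twist of the opposite sign about $a_2$. This is the figure-eight knot exterior, with longitude $\partial T$. The torus $S^1\times u$ lies in the region where nothing was changed, so it is as described.

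The remaining part of $C_0$ is
\[ \bigl((S^1\times D^2)\setminus\nu(\{0\}\times\delta)\bigr)\times s. \]
It is attached to $M$ along $\Theta\times s$, where $\Theta$ is the torus $S^1\times\partial D^2$ with two disks removed. Removing from the solid torus $S^1\times D^2$ both the diameter $\{0\}\times\delta$ and the core circle leaves $\Theta\times I$. Putting back the rest of the core circle attaches one $3$--dimensional $2$--handle. After taking the product with $s$, we see that $C_0$ is $M$ together with one $4$--dimensional $2$--handle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Standard}]
Let $M_1$ be the result of performing on $M$ the torus surgery along $S^1\times u$ which turns $C_0$ into $C_1$. By Lemma~\ref{L:Product}, $C_1$ and $C_0$ are obtained from $M_1$ and $M$ by attaching a $2$--handle along the same framed circle $c\subset\partial M_1=\partial M$. A $2$--handle together with its mirror image forms a copy of $D^2\times S^2$. So $C_1\cup-C_0$ is the result of surgery on the circle $c$ in
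\[ X=M_1\cup-M. \]

We first identify $X$. The double of $M$ is
\[ \partial(J\times D^2)=(J\times S^1)\cup(\partial J\times D^2), \]
and in it $S^1\times u$ is isotopic to $\partial J\times\{0\}$. The curve $u$ bounds a punctured torus in $T\times\{1/2\}$, so its Seifert framing is the product framing. Let $\mu$ and $l$ be the meridian and longitude of $J$, and let $w$ be the circle factor of $J\times S^1$. Then
\[ X=(J\times S^1)\cup(T^2\times D^2),\qquad\text{with $\partial D^2$ glued to $w\pm l$.} \]
Equivalently, $X$ is the open book with page $J$ whose monodromy is a full twist in the longitudinal direction along a boundary-parallel torus. This is the manifold obtained from $S^4$ by surgery on the $(\pm1)$--roll spin of the figure-eight knot~\cite{Litherland}.

Surgery on the circle $\mu\subset X$ reverses this. With one framing it gives $S^4$, and with the other it gives the Gluck twist on the roll spun knot. Naylor and Schwartz~\cite{NaylorSchwartz} proved that the Gluck twist on any twist-roll spin of a knot with unknotting number one is diffeomorphic to $S^4$. The figure-eight knot has unknotting number one, so both surgeries on $\mu$ give $S^4$. It now suffices to find a diffeomorphism of $X$ carrying $\mu$ to $c$, as unoriented circles.

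In $\pi_1(X)$ we have $w=l^{\mp1}$. So $\pi_1(X)$ is the quotient of $\pi_1(J)=\pi_1(T)\rtimes\langle\mu\rangle$ obtained by making $l=[a_1,a_2]$ central. That is,
\[ \pi_1(X)=H\rtimes\langle\mu\rangle, \]
where $H$ is the integral Heisenberg group, with center $\langle l\rangle$. The element $\mu$ acts on $H/\langle l\rangle=\Z^2$ by the monodromy matrix $A'$ of the figure-eight knot, and $A'-\id$ is invertible over $\Z$.

Since $C_1\cup-C_0$ is a homology sphere, $c$ generates $H_1(X)=\Z$. After reversing $c$ if necessary, we can write $c=h\mu$ with $h\in H$. Conjugating by $k\in H$ changes the image of $h$ in $\Z^2$ by $(\id-A')k$. So $c$ is conjugate to $l^j\mu$ for some $j\in\Z$.

Let $p:J\to S^1$ be the fibration, and for $m\in\Z$ consider the diffeomorphism $(x,t)\mapsto(x,t+m\,p(x))$ of $J\times S^1$. On the boundary $3$--torus we may take it to be linear. It fixes the classes $l$ and $w$, and hence the class $w\pm l$, so it extends over $T^2\times D^2$. It carries $\mu$ to $w^m\mu=l^{\mp m}\mu$, which for a suitable $m$ is freely homotopic to $c$. Homotopic circles in a $4$--manifold are isotopic, and this completes the proof.
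\end{proof}

\section{The invariant depends on only one side}\label{S:OneSide}

Let $G=\Pin(2)$. We work with stable $G$--maps for the universe $\R^\infty\oplus\widetilde\R^\infty\oplus\mathbb H^\infty$, and with their restrictions to $S^1\subset G$. Let $\epsilon:G_+\to S^0$ be the collapse map. By the Wirthm\"uller isomorphism,
\[ \pi_0^G(\Sigma^{-1}G_+)=\pi_1^G(G_+)\cong\Z. \]
We quote the following four results.

\smallskip
\noindent\textbf{(A) Homology spheres} (\cite{LinMukherjee} and \cite[Section~2]{KPT}). Let $X$ be an oriented homology $4$--sphere. Its Bauer--Furuta invariant $\BF(X)\in\pi_0^G(S^0)$ is the identity. The reduced families invariant $\FBF(X,f)\in\pi_1^G(S^0)$ of an orientation preserving diffeomorphism $f$ is independent of the spin lift of $f$. It lies in the kernel of the $S^1$--fixed point map, which is a group $\{0,\alpha\}$ of order two. The homomorphism $\LM_X$ is defined by $\FBF(X,f)=\LM_X(f)\,\alpha$.

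This kernel is the image of $\pi_1^G(EG_+)$. The Adams isomorphism identifies that group with $\pi_1^s$ of the Thom space of the line bundle $\widetilde\R$ over $BG$, which is generated by its bottom cell. So $\pi_1^G(G_+)\to\pi_1^G(EG_+)$ is onto, and
\begin{equation}\label{E:Alpha}
\epsilon\circ t=\alpha\qquad\text{for either generator $t$ of $\pi_1^G(G_+)$.}
\end{equation}

\smallskip
\noindent\textbf{(B) Gluing} (\cite{Man03,Man07,KLS}, and \cite{LinMukherjee} for diffeomorphisms). Let $\SWF(Y)$ be the Seiberg--Witten Floer $G$--spectrum of $Y$. Homology balls $C$ and $C'$ with $\partial C=Y=-\partial C'$ have relative invariants
\[ \BF(C):S^0\to\SWF(Y),\qquad \BF(C'):\SWF(Y)\to S^0. \]
Diffeomorphisms $f$ of $C$ and $f'$ of $C'$ which are the identity near the boundary have reduced families invariants
\[ \FBF(C,f):S^1\to\SWF(Y),\qquad\FBF(C',f'):\Sigma\,\SWF(Y)\to S^0. \]
These are defined using the quaternionic trivialization of the Dirac index bundle over the circle, which is unique up to homotopy. Omitting suspensions from the notation, we have
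\begin{align}
\BF(C\cup C')&=\BF(C')\circ\BF(C),\label{E:Glue0}\\
\FBF(C\cup C',f\cup\id)&=\BF(C')\circ\FBF(C,f),\label{E:Glue1}\\
\FBF(C\cup C',\id\cup f')&=\FBF(C',f')\circ\BF(C).\label{E:Glue2}
\end{align}
In these formulas the family is a product near $Y$, so the Floer spectrum carries no parameters.

The formulas hold $S^1$--equivariantly, with the usual shifts in degree, when a piece on which the diffeomorphism is the identity is replaced by any spin$^c$ manifold with $b_1=0$. The index bundle of the closed family is then trivialized by adding the constant trivialization on that piece to the quaternionic trivialization on the other.

\smallskip
\noindent\textbf{(C) The Floer spectrum} (\cite[Section~5]{Man14}). For $Y=\Sigma(2,3,13)$,
\[ \SWF(Y)\simeq S^0\vee\Sigma^{-1}G_+. \]
We fix such an equivalence, and call $\Sigma^{-1}G_+$ the \emph{free summand}.

\smallskip
\noindent\textbf{(D) Seiberg--Witten invariants} (\cite{BauerFuruta}). For a closed spin$^c$ $4$--manifold with $b_1=0$ and $b^+>1$, the Seiberg--Witten invariant is the image of the $S^1$--equivariant Bauer--Furuta invariant under a homomorphism to $\Z$.

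\begin{lemma}\label{L:Rigid}
The map $\BF(C')$ is the same for all homology balls $C'$ with boundary $-Y$. It is zero on the free summand and is an equivalence on the summand $S^0$. Moreover,
\[ \BF(C_1)-\BF(C_0)\in\pi_0^G(\Sigma^{-1}G_+). \]
\end{lemma}

\begin{proof}
Stable $G$--maps $\Sigma^{-1}G_+\to S^0$ form the group $\pi_{-1}^s=0$. So $\BF(C')$ is determined by its restriction $e$ to $S^0$, an element of the commutative ring $\pi_0^G(S^0)$. Let $e_n$ be the component of $\BF(C_n)$ in the same ring. Since $C_n\cup C'$ is a homology sphere, (A) and~\eqref{E:Glue0} give $e\,e_n=1$ for $n=0,1$. Therefore $e=e_0^{-1}$ does not depend on $C'$, and $e_1=e_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:OneSide}(1)]
After an isotopy, $\tau$ is supported in a collar of the boundary of $C$. By~\eqref{E:Glue1},
\[ \FBF(C\cup C',\tau)=\BF(C')\circ\FBF(C,\tau). \]
The right side does not depend on $C'$, by Lemma~\ref{L:Rigid}.
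\end{proof}

\section{Telling the two sides apart}\label{S:TwoSides}

We now push the twist to the other side of $Y$. Fix a homology ball $C'$ with boundary $-Y$, for example $-C_0$. Let $\tau$ be supported in a collar of $\partial C'$, and set
\[ \Psi=\FBF(C',\tau):\Sigma\,\SWF(Y)=S^1\vee G_+\longrightarrow S^0. \]
Stable $G$--maps $G_+\to S^0$ form the group $\pi_0^s=\Z$, generated by $\epsilon$. So the restriction of $\Psi$ to $G_+$ is $k\epsilon$ for some integer $k$. By~\eqref{E:Glue2} and Lemma~\ref{L:Rigid},
\begin{equation}\label{E:Difference}
\bigl(\ell(C_1)-\ell(C_0)\bigr)\,\alpha=k\,\epsilon\circ\bigl(\BF(C_1)-\BF(C_0)\bigr).
\end{equation}
We evaluate the two factors on the right separately.

\begin{lemma}\label{L:Generator}
The class $\BF(C_1)-\BF(C_0)$ generates $\pi_0^G(\Sigma^{-1}G_+)\cong\Z$.
\end{lemma}

\begin{proof}
Take $(W,\s)$ from Lemma~\ref{L:K3}. Restricting to $S^1$, composing with the relative invariant of $(W,\s)$, and applying (D) defines a homomorphism $\pi_0^G(\SWF(Y))\to\Z$. By the gluing formula it takes $\BF(C_n)$ to $\SW(C_n\cup W,\s)$. So it takes the difference to $\pm1$, and the difference must be a generator.
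\end{proof}

\begin{proposition}\label{P:Odd}
The integer $k$ is odd.
\end{proposition}

The idea is to test $\Psi$ against a filling of $Y$ over which the circle action extends. With such a filling the twist is isotopic to the identity, and its invariant records only the weights of the action on the index of the Dirac operator.

\begin{proof}
Let $R$ be an invariant compact neighborhood of the exceptional set in the minimal resolution of $x^2+y^3+z^{13}=0$. Then $\partial R=Y$, and $\rho$ extends to a holomorphic action on $R$. The star-shaped resolution has central weight $-1$ and legs $(-2)$, $(-3)$ and $(-7,-2)$. After three blow-downs, the exceptional set of $R$ consists of a cuspidal rational curve $E$ with $E^2=-1$, and a smooth rational curve $E'$ with $E'^2=-2$ meeting $E$ once. Thus $R$ is negative definite of signature $-2$. By adjunction its canonical class is $K=-2E-E'$, so that $K\cdot E=1$ and $K^2=-2$.

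Let $\s_a$ be the canonical spin$^c$ structure of $R$, and let $\s_b=\s_a\otimes\mathcal O(-E)$. Their first Chern classes are $-K$ and $-K-2E$. Both have square $-2$, equal to the signature. So their relative invariants are $S^1$--maps
\[ p_a,\ p_b:S^0\to\SWF(Y). \]
The composites $\BF(C')\circ p_a$ and $\BF(C')\circ p_b$ are Bauer--Furuta invariants of the closed negative definite manifold $X=R\cup C'$. They are stable $S^1$--maps $S^0\to S^0$ of degree one on fixed points, and hence have nonequivariant degree one.

For the rest of the proof we forget all group actions on spectra. By the last paragraph and Lemma~\ref{L:Rigid}, $p_a-p_b$ factors through the free summand. Therefore
\[ \Psi\circ p_a-\Psi\circ p_b\in\pi_1^s=\{0,\eta\} \]
is a multiple of $k$. We will show that it equals $\eta$.

The mapping torus $\mathcal X\to S^1$ of $\tau:X\to X$ contains the product subbundle $S^1\times R$. It is also a trivial bundle, because rotating $R$ through a full turn of $\rho$ unwinds $\tau$ to the identity. The two resulting product structures on the subbundle differ by
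\[ (\theta,q)\mapsto(\theta,\rho_{\pm\theta}(q)). \]
For $i\in\{a,b\}$, give $\mathcal X$ the fiberwise spin$^c$ structure which is constantly $\s_i$ on $S^1\times R$ and comes from the spin structure on the mapping torus of $C'$. Since $H^1(X)=0$, a spin$^c$ structure on $S^1\times X$ is determined by its restriction to a fiber. So $\mathcal X$ is also trivial as a family of spin$^c$ manifolds.

The Dirac index bundle of this family has rank zero, and it now has two trivializations. The first, $t_i$, is the one used in (B). It is constant on $S^1\times R$ and quaternionic on the rest. The second, $t_i'$, comes from the triviality of the whole family. They differ by an integer $w_i\in\pi_1(U)$. Because the index has rank zero, $w_i$ is unaffected if the spin$^c$ trivialization is changed by a loop of scalars.

Computed with $t_i'$, the reduced families invariant of $\mathcal X$ is zero. Computed with $t_i$, it is $\Psi\circ p_i$, by~\eqref{E:Glue2}. The invariant of a fiber has degree one, and the $J$--homomorphism takes a generator of $\pi_1(U)$ to $\eta$. Hence
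\[ \Psi\circ p_i=w_i\,\eta. \]

It remains to show that $w_a-w_b$ is odd. The curve $E$ is invariant, so both spin$^c$ structures on $R$ are equivariant for $\rho$. The canonical section of $\mathcal O(E)$ identifies them equivariantly away from $E$. The difference of the two Dirac symbols is therefore an equivariant $K$--theory class $\sigma$ on $T^*R$, with compact support lying over the interior of $R$.

By excision, the difference of the two index bundles is the index bundle of $\sigma$ on the subbundle with fiber $R$. Here $t_a-t_b$ is the trivialization coming from the first product structure on that subbundle, as the contributions from $C'$ cancel. Similarly, $t_a'-t_b'$ is the one coming from the second. Since the product structures differ by $\rho$, the integer $w_a-w_b$ is, up to sign, the weight of the circle on the determinant of the virtual representation $\ind(\sigma)$.

We compute this index in an equivariant smooth projective compactification of the resolution. The Dirac operators there are Dolbeault operators, so
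\[ \ind(\sigma)=\chi(\mathcal O)-\chi(\mathcal O(-E))=H^0(\mathcal O_E)-H^1(\mathcal O_E). \]
Near the cusp of $E$, the resolution has coordinates $x'=x/z^6$ and $y'=y/z^4$. They have weights $3$ and $2$, and $E$ is given by $x'^2+y'^3=0$. Thus a local parameter $\zeta$ on the normalization of $E$ has weight one. The space $H^0(\mathcal O_E)$ consists of constants and has weight zero. Since the normalization is rational,
\[ H^1(\mathcal O_E)\cong\C[\zeta]/\C[\zeta^2,\zeta^3]=\C\,\zeta, \]
which has weight $\pm1$. So $w_a-w_b=\pm1$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:OneSide}(2)]
By Lemma~\ref{L:Generator} and~\eqref{E:Alpha}, the right side of~\eqref{E:Difference} is $k\alpha$. By Proposition~\ref{P:Odd} this is $\alpha$. Hence $\ell(C_1)-\ell(C_0)=1$.
\end{proof}

\section{Mirror images}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
By Theorem~\ref{T:Standard} we may identify $S^4$ with $C_1\cup_Y-C_0$ as an oriented manifold. Let $\tau$ be the Dehn twist along $Y$. Then $\LM(\tau)=\ell(C_1)$.

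Reversing orientation gives $-S^4=C_0\cup_Y-C_1$, and the same diffeomorphism $\tau$ is the Dehn twist along $Y$ for this decomposition, or its inverse. So $\LMbar(\tau)=\ell(C_0)$. By Theorem~\ref{T:OneSide}, the pair $(\LM(\tau),\LMbar(\tau))$ is $(1,0)$ or $(0,1)$. In the second case, compose the embedding of $Y$ with $r$, which exchanges the two values. Then $\tau$ has invariants $(1,0)$ and $\overline\tau$ has invariants $(0,1)$.

Finally, $\LM$ vanishes on $\mathcal M_0$ by~\cite{KPT}. The mirror image of a twin with an unknotted component is again such a twin, so $\mathcal M_0$ is preserved by $f\mapsto\overline f$. Hence $\LMbar$ vanishes on $\mathcal M_0$ too.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Group}]
Both $\tau$ and $\tau^{-1}$ have invariants $(1,0)$, while $\overline\tau$ has invariants $(0,1)$. The group $\pi_0(\Diff(S^4))$ is the semidirect product of $\pi_0(\Diff^+(S^4))$ with the group of order two generated by $r$. Conjugation by $r$ exchanges $\LM$ and $\LMbar$. So the surjection of Theorem~\ref{T:Main} extends to a surjection onto $(\Z/2\oplus\Z/2)\rtimes\Z/2$, in which the last factor exchanges the first two. This is the dihedral group of order eight. Lastly, $(r\circ\tau)^2=\overline\tau\circ\tau$ has invariants $(1,1)$, so it is not isotopic to the identity.
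\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:RP4}]
Isotope $\tau$ to a diffeomorphism $f$ supported in a small ball. Projecting that ball to $\RP^4$ and extending by the identity gives a diffeomorphism $g$ of $\RP^4$. It is topologically isotopic to the identity by the Alexander trick.

The orientation preserving lift of $g$ is $\widetilde g=f\circ(\iota\circ f\circ\iota)$, where $\iota$ is the antipodal map. Since $\iota$ is isotopic to $r$,
\[ \LM(\widetilde g)=\LM(\tau)+\LMbar(\tau)=1. \]
A smooth isotopy from $g$ to the identity would lift to an isotopy from $\widetilde g$ to an orientation preserving deck transformation, that is, to the identity. So there is no such isotopy.

Suppose that a positive scalar curvature metric on $S^4$ can be joined through such metrics to its pullback under $h\in\Diff^+(S^4)$. Then $\LM(h)=0$ by~\cite{KPT}. The hypothesis does not involve the orientation, so $\LMbar(h)=0$ as well. Therefore the pullbacks of the round metric under $\id$, $\tau$, $\overline\tau$ and $\tau\circ\overline\tau$ lie in four different components. Likewise, the round metric on $\RP^4$ and its pullback under $g$ lie in different components, because a path between them would lift to $S^4$ and force $\LM(\widetilde g)=0$.
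\end{proof}

\begin{thebibliography}{99}

\bibitem{BauerFuruta} S.~Bauer and M.~Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants: I}, Invent. Math. 155 (2004), 1--19.

\bibitem{Cerf} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem{FSKnots} R.~Fintushel and R.~Stern, \emph{Knots, links, and $4$--manifolds}, Invent. Math. 134 (1998), 363--400.

\bibitem{FSDoubleNode} R.~Fintushel and R.~Stern, \emph{Double node neighborhoods and families of simply connected $4$--manifolds with $b^+=1$}, J. Amer. Math. Soc. 19 (2006), 171--180.

\bibitem{GGH} D.~Gabai, D.~Gay and D.~Hartman, \emph{Pseudo-isotopy and diffeomorphisms of the $4$--sphere I: loops of spheres}, arXiv:2505.12088.

\bibitem{Gay} D.~Gay, \emph{Diffeomorphisms of the $4$--sphere, Cerf theory and Montesinos twins}, Algebr. Geom. Topol. (2025); arXiv:2102.12890.

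\bibitem{GayHartman} D.~Gay and D.~Hartman, \emph{Relations amongst twists along Montesinos twins in the $4$--sphere}, arXiv:2206.02265.

\bibitem{Gompf} R.~Gompf, \emph{Infinite order corks}, Geom. Topol. 21 (2017), 2475--2484.

\bibitem{GS} R.~Gompf and A.~Stipsicz, \emph{$4$--manifolds and Kirby calculus}, Graduate Studies in Mathematics 20, Amer. Math. Soc., 1999.

\bibitem{KPTDehn} S.~Kang, J.~Park and M.~Taniguchi, \emph{Exotic Dehn twists and homotopy coherent group actions}, arXiv:2409.11806.

\bibitem{KPT} S.~Kang, J.~Park and M.~Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the $4$--sphere}, arXiv:2611.37808.

\bibitem{KLS} T.~Khandhawit, J.~Lin and H.~Sasahira, \emph{Unfolded Seiberg--Witten Floer spectra, II: relative invariants and the gluing theorem}, J. Differential Geom. 124 (2023), 231--316.

\bibitem{KLMM} H.~Konno, J.~Lin, A.~Mukherjee and J.~Mu\~noz-Ech\'aniz, \emph{On four-dimensional Dehn twists and Milnor fibrations}, arXiv:2409.11961.

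\bibitem{KMT} H.~Konno, A.~Mallick and M.~Taniguchi, \emph{Exotic Dehn twists on $4$--manifolds}, arXiv:2306.08607.

\bibitem{KMPW} V.~Krushkal, A.~Mukherjee, M.~Powell and T.~Warren, \emph{Corks for exotic diffeomorphisms}, arXiv:2407.04696.

\bibitem{LinMukherjee} J.~Lin and A.~Mukherjee, \emph{Family Bauer--Furuta invariant, exotic surfaces, and Smale conjecture}, arXiv:2110.09686.

\bibitem{Litherland} R.~Litherland, \emph{Deforming twist-spun knots}, Trans. Amer. Math. Soc. 250 (1979), 311--331.

\bibitem{Man03} C.~Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. 7 (2003), 889--932.

\bibitem{Man07} C.~Manolescu, \emph{A gluing theorem for the relative Bauer--Furuta invariants}, J. Differential Geom. 76 (2007), 117--153.

\bibitem{Man14} C.~Manolescu, \emph{On the intersection forms of spin four-manifolds with boundary}, Math. Ann. 359 (2014), 695--728.

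\bibitem{NaylorSchwartz} P.~Naylor and H.~Schwartz, \emph{Gluck twisting roll spun knots}, Algebr. Geom. Topol. 22 (2022), 973--990.

\end{thebibliography}

\end{document}
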